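\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spl}{sp}

\begin{document}

\title[Arbitrary cubic hypersurfaces over function fields]{Arbitrary cubic hypersurfaces\\ over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

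\begin{abstract}
Over any global function field, it is shown that every cubic form in at least six variables satisfies the Hasse principle, and that weak approximation holds on the smooth locus of every geometrically integral cubic hypersurface of dimension at least $5$ which is not a cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K=\FF_q(B)$ be a global function field of characteristic $p$, and let $X\subset\PP_K^{n-1}$ be the hypersurface cut out by a cubic form $F$. For non-singular $X$, a conjecture of Colliot-Th\'el\`ene \cite{CT03} predicts the Hasse principle and weak approximation whenever $n\geq 5$. Browning and Vishe \cite{BV} used the circle method to confirm this for $n\geq 8$, when $K=\FF_q(t)$ and $p>3$. Glas and Hochfilzer \cite{GH} have since reached $n=7$ for diagonal forms.

Geometric methods allow an arbitrary curve $B$. For $p\geq 7$, Tian \cite{T17} proved the Hasse principle when $n\geq 6$, and Tian and Zhang \cite{TZ} proved weak approximation when $n\geq 12$. Extending work of Hu \cite{Hu}, the latter authors also obtained weak approximation at the places of good reduction whose residue field has at least $11$ elements, given a rational point. All of these results require $X$ to be non-singular. Lee \cite{Lee} allows singularities, provided that $n$ is large in terms of the dimension of the singular locus. Over number fields, Swarbrick Jones \cite{SJ} has treated weak approximation with arbitrary singularities for $n\geq 19$.

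Our main result lowers the number of variables in the theorem of Browning and Vishe, and removes its hypotheses on the curve, the characteristic and the singularities. We write $X^\circ$ for the smooth locus of $X$.

\begin{theorem}\label{t:WA}
Let $K$ be any global function field. Let $X\subset\PP_K^{n-1}$ be a geometrically integral cubic hypersurface which is not a cone over $\bar K$, with $n\geq 7$. Then $X^\circ$ satisfies the Hasse principle and weak approximation over $K$.
\end{theorem}

Cones have to be excluded, as one sees from cones over plane cubics. For the Hasse principle alone we can save another variable, and no hypothesis on $F$ is needed.

\begin{theorem}\label{t:HP}
Let $K$ be any global function field and let $F$ be any cubic form over $K$ in $n\geq 6$ variables. If $F$ has a non-trivial zero in every completion of $K$, then it has a non-trivial zero in $K$.
\end{theorem}

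We fall short of the conjectured weak approximation for non-singular $X$ with $n=5$ or $6$, where we have only the following partial result. Call $x\in X^\circ(K_v)$ \emph{tangential} if there is a $K_v$-line, not contained in $X$, which meets $X$ in $2y+x$ for some $y\in X^\circ(K_v)$. Let $X(K_v)^{\tan}$ be the closure of the set of tangential points. It is non-empty if $X$ is non-singular and has a $K_v$-point.

\begin{theorem}\label{t:five}
Let $X\subset\PP_K^{n-1}$ be a non-singular cubic hypersurface with $n\geq 5$, having points in all completions of $K$. Then the closure of $X(K)$ in $\prod_v X(K_v)$ contains $\prod_v X(K_v)^{\tan}$. Moreover, $X(K_v)^{\tan}$ contains every point at which the second fundamental form of $X$ is isotropic over $K_v$.
\end{theorem}

The proofs are geometric and, unlike that of \cite{BV}, give no asymptotic formula. Rational points are first found on surface sections. Tian \cite{T25} has proved the local--global principle for zero-cycles on rational surfaces over $K$, away from $p$, and Alexeev and Schreieder \cite{AS} have completed the proof of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces. An application of the latter theorem to the Hasse principle for cubic hypersurfaces is attributed in \cite[\S1]{AS} to Colliot-Th\'el\`ene and Wittenberg, and we claim no novelty for the Hasse principle in the non-singular case. In \S\ref{s:surf} we derive the statement that we need from work of Koll\'ar and Tian \cite{KT}, in a way which includes $p=3$.

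If $X$ is singular then all of its surface sections may carry Brauer classes of order $3$, or may themselves be singular. These possibilities are analysed in \S\ref{s:gal} and \S\ref{s:two}. In \S\ref{s:tan} we pass from the existence of rational points to the approximation of tangential points, by running the chord and tangent process of Segre and Manin \cite{Manin} over a quadratic extension of $K$ in which the relevant places split. Descent through quadratic extensions of the constant field already appears in \cite{Hu,TZ}.

When $n\geq 7$ the second fundamental form has at least five variables, and so is isotropic. On a singular hypersurface this need not produce tangential points, because an isotropic direction may span a line along which the tangent hyperplane is constant. In \S\ref{s:WA} we deal with this by approximating along these lines. Theorem \ref{t:HP} is completed in \S\ref{s:HP}, where two exceptional families are handled by class field theory.

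\section{Auxiliary facts about cubic hypersurfaces}

\subsection{Notation}\label{s:not}
Over any field one has
\begin{equation}\label{eq:exp}
F(sx+tw)=s^3F(x)+s^2t\,w.\nabla F(x)+st^2\,x.\nabla F(w)+t^3F(w).
\end{equation}
For $x\in X^\circ$, let $T_x=\{w: w.\nabla F(x)=0\}$ be the tangent hyperplane, viewed as a vector space or a projective space according to context. The second fundamental form at $x$ is the quadratic form $x.\nabla F(w)$ on $T_x/\langle x\rangle$. Let $\Theta$ be the symmetric trilinear form given by the third derivatives of $F$, so that
\begin{equation}\label{eq:theta}
\begin{split}
u.\nabla F(w+w')&=u.\nabla F(w)+\Theta(u,w,w')+u.\nabla F(w'),\\
\Theta(u,w,w)&=2u.\nabla F(w).
\end{split}
\end{equation}

We call $X$ \emph{admissible} if it is geometrically integral and geometrically not a cone. An admissible cubic with a singular rational point is rational, by projection from that point. Thus an admissible cubic with a $K_v$-point has a smooth $K_v$-point. The codimension of $\Sing X$ is always taken in $X$, and is infinite if $X$ is non-singular.

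We say that a line \emph{cuts out} $a+b+c$ if it is not contained in $X$ and meets $X$ in this cycle. If $a\neq b$ we then write $c=a\circ b$. For $a\in X^\circ$, the map $b\mapsto a\circ b$ is a birational self-map of $X$. A \emph{quadratic tower} is a finite succession of quadratic field extensions, not necessarily separable. By taking the third point on a line, one sees that a cubic with a point over a quadratic tower has a point over the ground field.

We shall use the following standard facts freely. The fields $K$ and $K_v$ are $C_2$. If $t\in K\setminus K^p$ then $1,t,\dots,t^{p-1}$ is a basis of $K$ over $K^p$, and of $K_v$ over $K_v^p$. In particular, for $p=3$, a form $\sum a_ix_i^3$ in $m$ variables vanishes on a $K$-subspace of dimension at least $m-3$. A geometric component of a $K$-scheme which has multiplicity less than $p$ is defined over the separable closure $K_s$. Finally, on a smooth geometrically irreducible variety, the $K_v$-points of a proper closed subset are nowhere dense.

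\subsection{Linear sections}
Let $W$ be the space of vectors $w$ for which the quadratic form $w.\nabla F$ vanishes identically. If $X$ is geometrically integral, then $W$ is the intersection of all the $T_x$.

\begin{lemma}\label{l:basic}
Let $X$ be admissible over an algebraically closed field, with $n\geq 5$.
\begin{enumerate}
\item[(i)] We have $\dim W\leq n/2$, and $\PP(W)$ is disjoint from $X$ or contained in $X^\circ$.
\item[(ii)] A general hyperplane section $X\cap H$ is admissible, with singular locus $H\cap\Sing X$.
\item[(iii)] If $n\geq 6$ then $X$ is normal.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:exp}, a singular point of $X$ in $\PP(W)$ would be a vertex. If $p\neq 2$ then $\nabla F$ vanishes on $W$, by \eqref{eq:theta}. Hence $\PP(W)$ misses $X$ and $\dim W\leq 1$. If $p=2$ then $F$ vanishes on $W$, by Euler's identity. The map $\nabla F:W\to W^\perp$ has no non-trivial zero, whence $\dim W\leq n-\dim W$.

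In (ii), Bertini's theorem leaves only the exclusion of cones. If $X\cap H$ has vertex $x$, then $H$ divides both of the forms $w.\nabla F(x)$ and $x.\nabla F(w)$ in $w$, which are not both zero. Each $x\in X$ therefore accounts for at most two hyperplanes.

If $\Sing X$ has a component of codimension one, then it is linear, since an integral plane cubic has at most one singular point. Thus $F\in(y_1,y_2)^2$ for linear forms $y_1,y_2$, and $F$ involves at most five linear forms. This proves (iii).
\end{proof}

Let $Z$ be a normal admissible cubic surface over an algebraically closed field. Its minimal resolution is a weak del Pezzo surface \cite{HW,Dem}. Thus $Z$ contains finitely many lines, and its singularities are rational double points whose types form a subsystem of $E_6$. In particular there are at most four of them, and two of the same type are of type $A_1$ or $A_2$. Every singular point lies on a line, and the line joining two of them lies in $Z$. No three are collinear, since $\nabla F$ would vanish on their line, and no four are coplanar, since their plane would contain six lines. Hence they are linearly independent.

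We write $Z'$ for the complement of the lines in $Z$. For $b\in Z'$, the tangent plane section $D_b$ of $Z$ at $b$ is an integral cubic curve with a double point at $b$.

\subsection{Tangent sections}
A \emph{flag} consists of a point $y\in X^\circ$ and linear spaces $y\in\ell\subset\Pi\subset H\subset T_y$ of dimensions $1$, $2$ and $3$. Flags form a smooth geometrically irreducible variety.

\begin{lemma}\label{l:flag}
Let $X$ be admissible and normal, with $n\geq 5$. A general flag has the following properties.
\begin{enumerate}
\item[(i)] The curve $D=X\cap\Pi$ is geometrically integral, lies in $X^\circ$ and has a double point at $y$. The line $\ell$ cuts out $2y+x$ with $x\neq y$.
\item[(ii)] If $n\geq 7$ then $D$ is disjoint from $\PP(W)$.
\item[(iii)] If $\Sing X$ has codimension at least $3$, then $Z=X\cap H$ is a normal admissible surface contained in $X^\circ$.
\end{enumerate}
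\end{lemma}

\begin{proof}
The conditions are open, so it suffices to satisfy each by some flag. For (i) we take a curve $D_b$ on a general surface section. For (ii), note that $\PP(W)$ has codimension at least $3$ in $T_y$ and does not contain a general $y$.

For (iii) we may assume that $n=5$, by Lemma \ref{l:basic}(ii). Then $\Sing X$ is finite and disjoint from $\PP(W)$, so $H=T_y$ misses it for general $y$. If $Z$ were singular along a curve, then $\nabla F$ would be a multiple of $\nabla F(y)$ along it, and so would vanish at some point of $Z$. Thus $Z$ is normal. By (i) the point $y$ is not a vertex, and a cone with any other vertex would be singular along a line through $y$.
\end{proof}

In particular, for general $y$ the section $Z_y=X\cap T_y$ is geometrically integral, with a double point at $y$.

\section{Zero-cycles on cubic surfaces}\label{s:surf}

We shall need the following results.
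\begin{enumerate}
\item[(A)] A non-singular cubic surface over any field has a rational point if it has a zero-cycle of degree prime to $3$ \cite[Thm.~1.2]{AS}. It is then unirational \cite{Kollar}.
\item[(B)] Let $\cY$ be a smooth projective variety over $\FF_q$, fibred over a curve with smooth separably rationally connected general fibre. Let $A_1$ denote $1$-cycles modulo algebraic equivalence. Then every Galois invariant element of $A_1(\cY_{\bar\FF_q})$ comes from $A_1(\cY)$ \cite[Thm.~7]{KT}.
\item[(C)] Let $Y$ be a smooth geometrically integral variety with a rational point over a field $E$, and let $E'/E$ be Galois with finite group $\Gamma$. Then $M=K_2E'(Y)/K_2E'$ satisfies $H^1(\Gamma,M)=0$ and $M^\Gamma=K_2E(Y)/K_2E$. This is due to Colliot-Th\'el\`ene \cite{CT83} and Suslin \cite{Suslin}; see also \cite{Kahn}.
\end{enumerate}

For a surface $Y$ over $E$, let $\mathcal Z(Y)$ be the kernel of the divisor map from $\bigoplus_C E(C)^*$ to zero-cycles, where $C$ runs over the integral curves on $Y$. The next lemma follows the method of Bloch \cite{Bloch}, and its first assertion is in \cite{CT83}.

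\begin{lemma}\label{l:K2}
Let $Y$ be a non-singular cubic surface over a $C_1$-field $E$, whose lines are defined over the finite Galois extension $E'$. Then every zero-cycle of degree $0$ on $Y$ is rationally equivalent to $0$. Moreover, $\mathcal Z(Y)$ is generated by tame symbols of elements of $K_2E(Y)$, together with norms of pairs $(\ell,f)$, where $\ell\subset Y_{E'}$ is a line and $f\in E'^*$.
\end{lemma}

\begin{proof}
Put $P=\Pic Y_{E'}$. Since $Y_{E'}$ is the blow-up of $\PP^2$ in six rational points, there are exact sequences
\begin{gather*}
0\to M\to \mathcal Z(Y_{E'})\to P\otimes E'^*\to 0,\\
0\to \mathcal Z(Y_{E'})\to \textstyle\bigoplus_C E'(C)^*\to\{\text{zero-cycles of degree $0$}\}\to 0.
\end{gather*}
As $E$ is $C_1$, we have $Y(E)\neq\emptyset$, and the $\Gamma$-module $E'^*$ is cohomologically trivial. Hence so is $P\otimes E'^*$. By (C), the first sequence gives $H^1(\Gamma,\mathcal Z(Y_{E'}))=0$. Taking invariants in the second proves the first assertion and shows that $\mathcal Z(Y)=\mathcal Z(Y_{E'})^\Gamma$. The second assertion follows from (C), since every invariant of $P\otimes E'^*$ is a norm and the lines generate $P$.
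\end{proof}

For $p\neq 3$ the following result is also a consequence of \cite{T25} and (A).

\begin{lemma}\label{l:surf}
Let $Y$ be a non-singular cubic surface over $K$ with points in all completions. Put $P=\Pic Y_{K_s}$ and $G=\Gal(K_s/K)$. If the group of coinvariants $P_G$ has no element of order $3$, then $Y(K)$ is Zariski dense in $Y$.
\end{lemma}

\begin{proof}
By resolution of singularities for threefolds \cite{CP}, there is a smooth projective threefold $\cY\to B$ over $\FF_q$ with generic fibre $Y$. Its fibres are non-singular cubic surfaces outside a finite set $S$ of places. Bars will denote base change to $\bar\FF_q$, and $\phi$ the Frobenius automorphism. For a closed point $b\in\bar B$, let $\cY_b$ be the base change of $\bar\cY$ to the complete local ring at $b$, whose fraction field we call $E_b$. Both $E_b$ and $E=\bar\FF_q(B)$ are $C_1$.

A curve on $Y_{K_s}$ spreads out to a flat family over a finite cover of $\bar B$, whose fibres are algebraically equivalent on $\bar\cY$. This defines a $G$-equivariant homomorphism $\spl:P\to A_1(\bar\cY)$. Its image contains the class of every curve in a fibre not lying over $S$, because such a class is a combination of lines.

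We claim that the image also contains the class of any $1$-cycle $w$ in the fibre at $b$ which is rationally equivalent to $0$ on $\cY_b$. Write $w$ as a sum of divisors of functions on surfaces in $\cY_b$. The surfaces in the closed fibre contribute $0$ to $A_1(\bar\cY)$. The others define an element of $\mathcal Z(Y_{E_b})$, to which we apply Lemma \ref{l:K2}. The tame symbol of $\xi\in K_2E_b(Y)$ contributes $0$, since its divisor is cancelled by the divisors of the tame symbols of $\xi$ along the components of the closed fibre. The norm of $(\ell,f)$ contributes $\operatorname{ord}(f)\spl(\ell)$. This proves the claim.

Choose $x_v\in Y(K_v)$ for $v\in S$, and let $x_b$ be the induced section of $\cY_b$ for each $b$ over $v$. Choose also a section of $\bar\cY\to\bar B$. By Lemma \ref{l:K2} over $E_b$, we may add vertical cycles to this section so as to obtain a $1$-cycle $\gamma$ which is rationally equivalent to $x_b$ on $\cY_b$, for every $b$ over $S$. The cycle $\phi\gamma$ has the same property. By Lemma \ref{l:K2} over $E$, the difference $\phi\gamma-\gamma$ is rationally equivalent to a vertical cycle, whose part at any $b$ over $S$ is then trivial on $\cY_b$. Hence
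$$
\phi\gamma-\gamma=\spl(D)\quad\text{in }A_1(\bar\cY),
$$
for some $D\in P$.

Intersecting with divisors on $\cY$ shows that $D$ is orthogonal to $P^G$, so that its image in $P_G$ is torsion. Thus $mD=\sum(g_i-1)D_i$ for suitable $g_i\in G$, $D_i\in P$ and an integer $m$ prime to $3$. Each $g_i$ acts on $\spl(P)$ as a power of $\phi$, whence $m\spl(D)=(\phi-1)\spl(D')$ for some $D'\in P$. The class $m\gamma-\spl(D')$ is therefore Galois invariant, and it has degree $m$ over $B$. By (B) there is a zero-cycle of degree $m$ on $Y$, and (A) completes the proof.
\end{proof}

\section{The Galois group of a surface section}\label{s:gal}

In this section $X$ is admissible over $K$, with $n\geq 5$, and $\Sing X$ has codimension at least $3$. The $3$-planes $H$ for which $X\cap H$ is a non-singular surface form a dense open subset $\mathcal H$ of the Grassmannian. Fix one such surface $Y$ over $\bar K$ and put $P=\Pic Y$. Let $G_0\subset G\subset W(E_6)$ be the geometric and arithmetic monodromy groups of the $27$ lines over $\mathcal H$.

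\begin{lemma}\label{l:div}
Let $\ell\subset Y$ be a line and let $\mathcal O$ be a $G_0$-stable set of lines on $Y$. Then there is an effective Weil divisor $R$ on $X_{\bar K}$ such that
$$
R|_Y=\mu\ell+\sum_{m\in\mathcal O,\ m.\ell=1}m
$$
for some $\mu\geq 0$. The class of $R|_Y$ is fixed by $G_0$.
\end{lemma}

\begin{proof}
Projection from $\ell$ is a conic fibration over $\PP^{n-3}$. Its discriminant $\Delta$ is a quintic, which meets the line $\lambda$ corresponding to $Y$ transversally in five points. Let $\Delta^\circ$ be the set of smooth points of $\Delta$ where the conic is a pair of distinct lines. It contains $\Delta\cap\lambda$, and these lines are parameterised by an \'etale double cover $\tilde\Delta\to\Delta^\circ$.

Two lines of $Y$ in the same component of $\tilde\Delta$ lie in the same $G_0$-orbit. Indeed, the pairs consisting of a line from that component and a member of $\mathcal H$ containing it form an irreducible variety. Let $R$ be the reduced divisor swept out by those components of $\tilde\Delta$ which contain a member of $\mathcal O$. It is part of the pull-back of $\Delta$, whose restriction to $Y\setminus\ell$ is reduced. This gives the formula. Finally, $R$ defines a line bundle on $X^\circ$, and hence on the whole family of surfaces over $\mathcal H_{\bar K}$.
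\end{proof}

\begin{lemma}\label{l:gal}
If $P_G$ has an element of order $3$, then there are linear forms over $\bar K$ such that
\begin{equation}\label{eq:tri}
F=l_1l_2l_3+m_1m_2m_3.
\end{equation}
\end{lemma}

\begin{proof}
The torsion subgroup of $P_G$ is dual to $H^1(G,P)$. By Swinnerton-Dyer \cite[Lemma 6]{SD} (see also \cite{EJ}), if the latter has an element of order $3$ then $G$ preserves each nine of a triple-nine. Equivalently, $G$ lies in a subgroup $W(3A_2)=S_3^3$. We may then label the lines $a_{ij},b_{jk},c_{ki}$, for $1\leq i,j,k\leq 3$, with the three factors permuting the three indices. Their components orthogonal to the hyperplane class are
$$
e_i-f_j,\qquad f_j-g_k,\qquad g_k-e_i,
$$
where $e_i,f_j,g_k$ are the standard weights of three orthogonal copies of $A_2$, each triple summing to $0$. The lines $b_{j'k}$ which meet $a_{ij}$ are those with $j'=j$. For each permutation $\sigma$, the three lines $a_{i\sigma(i)}$ are coplanar.

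Apply Lemma \ref{l:div} with $\ell=a_{ij}$ and with $\mathcal O$ the second nine. It shows that $G_0$ fixes $\mu e_i+(3-\mu)f_j$, and so fixes $i$ or $j$. This holds for all $i,j$, and similarly for the other two pairs of indices. Thus $G_0$ acts non-trivially on at most one index, and we may assume that it fixes every $a_{ij}$.

Call a line of $Y$ \emph{linear} if it is the restriction of an $(n-3)$-plane in $X$. This $(n-3)$-plane is unique, since no plane section of $Y$ contains a double line. Let $\ell,m,m'$ be a coplanar triple among the $a_{ij}$, and let $R,R'$ be the divisors constructed above for $\mathcal O=\{m\}$ and $\{m'\}$. The component of $\tilde\Delta$ containing $m$ contains no other line of $Y$, so it lies over a component of $\Delta$ of degree $1$. Hence $R+R'$ is contained in a hyperplane section which restricts to $\ell+m+m'$. It follows that $m$ or $m'$ is linear. By symmetry, two lines of the triple are linear. The corresponding $(n-3)$-planes meet at a smooth point of $X$, and so span a hyperplane. The residual intersection shows that the third line is linear too.

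The six permutations $\sigma$ now give six hyperplanes. The three even ones cut out the same sum of nine $(n-3)$-planes as the three odd ones. Since $X$ is normal, the two products of linear forms are proportional on $X$, which gives \eqref{eq:tri}.
\end{proof}

Note that \eqref{eq:tri} defines a singular hypersurface if $n\geq 5$, and a cone if $n\geq 7$.

\section{Singularities in codimension two}\label{s:two}

We begin with a special case in characteristic $3$.

\begin{lemma}\label{l:three}
Let $p=3$ and $n\geq 6$. Suppose that $F=y_1Q+cy_2^3$ over $\bar K$, where the quadratic form $Q|_{y_1=0}$ is irreducible. Then $X$ has a singular point of degree at most $2$ over $K$.
\end{lemma}

\begin{proof}
We have $dF=Q\,dy_1+y_1\,dQ$. The scheme $\nabla F=0$ therefore has the quadric $y_1=Q=0$ as a component of multiplicity one, and its other components have smaller dimension. This quadric and its span are thus defined over $K$. On the span the derivatives of the restriction of $F$ vanish, so that $F=y_1Q'+\sum a_ix_i^3$ in suitable coordinates over $K$. The sum has at least five variables, and so vanishes on a $K$-line in $y_1=0$. The zeros of $Q'$ on this line are singular on $X$.
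\end{proof}

\begin{lemma}\label{l:two}
Let $X$ be admissible over $K$, with $n\geq 6$, and suppose that $\Sing X$ has codimension $2$. Then $X$ has a singular point over a quadratic tower of $K$, except possibly when $n=6$, $p=3$ and $F$ is equivalent over $\bar K$ to one of
\begin{gather}
y_1(x_1y_1+x_2y_2+x_3y_3)+C(y_2,y_3),\label{eq:I}\\
x_1y_1^2+x_2y_1y_2+x_3y_2^2+y_3^2(\lambda y_1+cy_3).\label{eq:II}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Sigma$ be a component of $\Sing X_{\bar K}$ of dimension $n-4$. Suppose that it has degree $e$ and $m$ conjugates. A general surface section is normal and admissible, so $em\leq 4$. Its $e$ singular points on $\Sigma$ have a common type, which we call the type of $\Sigma$. They are linearly independent, so a general $\PP^4$ meets $\Sigma$ in a rational normal curve of degree $e$. The secants of $\Sing X$ lie in $X$, and those of a twisted cubic fill a $\PP^3$. Hence $e\neq 3$.

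We first reduce to the case in which $\Sigma$ is defined over $K_s$. If $p=2$ this is achieved by a purely inseparable extension, which is a quadratic tower. Let $p$ be odd. The multiplicity of the scheme $F=\nabla F=0$ along $\Sigma$ is at most the Tjurina number of the surface singularity. It is less than $p$ if the type is $A_1$, or if $p\geq 5$ and the type is $A_2$ or $A_3$.

If $e\geq 2$ the type is $A_1$ or $A_2$, and only the case of type $A_2$ with $p=3$ and $e=2$ remains. The quadric $\Sigma$ spans a space $y_1=y_2=0$ contained in $X$. Thus $F=y_1Q_1+y_2Q_2$, where $Q_1,Q_2$ restrict to multiples of the equation of $\Sigma$. After changing $y_1,y_2$ we have $F=y_1Q+y_2^2z$ for a linear form $z$. As the type is not $A_1$, we have $z\in\langle y_1,y_2\rangle$, and Lemma \ref{l:three} applies.

If $e=1$ then $F=\sum_{i=1}^{n-3}x_iq_i(y_1,y_2,y_3)+C(y_1,y_2,y_3)$, where the quadratic forms $q_i$ are linearly independent since $X$ is not a cone. If their span contains a non-singular form, the type is $A_1$. Otherwise we may assume that it contains $y_1y_2$. Expanding the determinant of $y_1y_2+sq$ in powers of $s$, for $q$ in the span, one finds that the span is $y_1\langle y_1,y_2,y_3\rangle$ or $\langle y_1^2,y_1y_2,y_2^2\rangle$, up to exchanging $y_1$ and $y_2$. Thus $n=6$ and $F$ has the shape \eqref{eq:I} with $C\neq 0$, or \eqref{eq:II} with $(\lambda,c)\neq(0,0)$. The type is $A_2$, or $A_3$ in the case of \eqref{eq:II} with $c=0$. This completes the reduction, apart from the stated exceptions.

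Now let $\Sigma$ be defined over $K_s$. If $m\leq 2$, then $\Sigma$ contains a smooth curve of genus $0$ defined over an extension of degree at most $2$. This curve has a point over a further extension of degree at most $2$. If $m\geq 3$, the conjugates are linear. The span of any two lies in $X$, so they meet in dimension $n-5$. No three lie in an $(n-3)$-plane, since this would give three collinear singular points on the surface. Hence they all contain a common $(n-5)$-plane, which is defined over $K$.
\end{proof}

\section{Approximation of tangential points}\label{s:tan}

Let $X$ be admissible over $K$, with points in all completions. Fix a finite non-empty set $S$ of places, and put $K_S=\prod_{v\in S}K_v$. Let $\Omega$ be the closure in $X(K_S)$ of the set of $K$-points of $X^\circ\setminus\PP(W)$. The object of this section is the following result.

\begin{theorem}\label{t:tan}
Suppose that either
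\begin{enumerate}
\item[(a)] $n\geq 5$, $\Sing X$ has codimension at least $3$, and $F$ is not of the shape \eqref{eq:tri}; or
\item[(b)] $n\geq 7$ and $\Sing X$ has codimension $2$.
\end{enumerate}
Then $\Omega$ contains the non-empty set $\prod_{v\in S}X(K_v)^{\tan}$.
\end{theorem}

Every admissible $X$ with $n\geq 7$ satisfies (a) or (b), by Lemma \ref{l:basic}(iii).

\subsection{Chords and tangents}

\begin{lemma}\label{l:exch}
Let $a\in\Omega$. Suppose that for each $v\in S$ there are points $b_v,b_v',c_v,c_v',d_v$ in $X^\circ(K_v)$ and $K_v$-lines cutting out
$$
a_v+b_v+b_v',\qquad 2b_v+c_v,\qquad 2b_v'+c_v',\qquad c_v+c_v'+d_v,
$$
where $b_v\neq a_v$, $c_v\neq c_v'$ and $d_v\notin\PP(W)$. Then $d\in\Omega$.
\end{lemma}

\begin{proof}
Choose a $K$-point $\mathbf a\notin\PP(W)$ of $X$ close to $a$. Then there are points $\beta_v\in X^\circ(K_v)$ arbitrarily close to $b_v$ with $\mathbf a\notin T_{\beta_v}$. The point $\beta'_v=\mathbf a\circ\beta_v$ is close to $b_v'$ and distinct from $\beta_v$. Choose a $K$-line through $\mathbf a$ which is very close to the line joining $\mathbf a$ and $\beta_v$, for each $v\in S$. Its residual intersection with $X$ is a point $\mathbf b\in X^\circ(L)$, for an \'etale quadratic algebra $L$. By Hensel's lemma we have $L\otimes K_S=K_S\times K_S$, and $\mathbf b$ is close to $(b,b')$.

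The tangent lines at $\mathbf b$ form a projective space over $L$. By weak approximation, one of them has a residual point $\mathbf c\in X(L)$ close to $(c,c')$. The line joining $\mathbf c$ to its conjugate is defined over $K$, and meets $X$ again in a $K$-point close to $d$.
\end{proof}

\begin{lemma}\label{l:sat}
For each $v\in S$, let $D_v$ be a geometrically integral plane section of $X$ over $K_v$ with a double point $y_v\in X^\circ(K_v)$. Suppose that there exists $a\in\Omega$ such that, for each $v$, we have $a_v\neq y_v$ and a line cuts out $2y_v+a_v$. Then $\Omega$ contains $\prod_{v\in S}(D_v\setminus y_v)(K_v)$.
\end{lemma}

\begin{proof}
The curve $D_v$ is rational. For general $d_v,c_v\in D_v(K_v)$, the point $c_v'=c_v\circ d_v$ is distinct from $c_v$ and $y_v$. We apply Lemma \ref{l:exch} with $b_v=b_v'=y_v$, and use the fact that $\Omega$ is closed.
\end{proof}

Every tangential point is a limit of points $x$ arising from general flags, as in Lemma \ref{l:flag}(i). To prove Theorem \ref{t:tan} we may therefore fix a general flag over $K_v$ for each $v\in S$, with associated $y_v,D_v,H_v,Z_v$, and show that
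\begin{equation}\label{eq:goal}
\prod_{v\in S}(D_v\setminus y_v)(K_v)\subset\Omega.
\end{equation}

\subsection{Treatment of case (a)}
We first construct $H\in\mathcal H(K)$, arbitrarily close to $H_v$ for all $v\in S$, such that Lemma \ref{l:surf} applies to $X\cap H$. By Lemma \ref{l:gal}, it suffices that this surface should have points in all completions, and that the Galois group of its lines should be all of $G$.

Hilbert's irreducibility theorem gives $H_0\in\mathcal H(K)$ with Galois group $G$. By Chebotarev's theorem there is a finite set $S_1$ of places, disjoint from $S$, at which $X\cap H_0$ has local points and whose Frobenius elements meet every conjugacy class of $G$. Any $H\in\mathcal H(K)$ close to $H_0$ at $S_1$ has these properties too. Its Galois group is then $G$, since no proper subgroup meets every conjugacy class.

Choose $H_1\in\mathcal H(K)$ close to $H_0$ at $S_1$ and close to $H_v$ for $v\in S$. Since $Z_v$ has smooth $K_v$-points, $X\cap H_1$ has local points at $S\cup S_1$. Choose a $K$-plane $\Pi\subset H_1$ such that $X\cap\Pi$ is a smooth curve. This curve has local points outside $S\cup S_1\cup S_2$, for a finite set $S_2$ disjoint from $S\cup S_1$. For $v\in S_2$, the span of $\Pi$ and a general point of $X(K_v)$ lies in $\mathcal H(K_v)$. The $3$-planes containing $\Pi$ form a projective space. We may therefore take $H\supset\Pi$ close to these spans at $S_2$ and close to $H_1$ at $S\cup S_1$.

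Lemma \ref{l:surf} now provides a $K$-point of $X\cap H$ outside $\PP(W)$. Letting $H$ tend to $(H_v)$ and using the compactness of $X(K_S)$, we obtain $a\in\Omega$ with $a_v\in Z_v(K_v)$ for all $v\in S$.

Next we use Lemma \ref{l:exch} to replace $a$ by a point $d$ with $d_v\in Z_v'$. Such a point lies outside $\PP(W)$, for otherwise \eqref{eq:exp} would show that its tangent plane section is a union of lines. We drop the index $v$, and note that $Z(K_v)$ is Zariski dense in $Z$.

Suppose that $a$ is singular on $Z$. Take $b\in Z'(K_v)$, $b'=a$ and a general $c\in D_b(K_v)$. For general $c'\in Z(K_v)$ there is a line cutting out $2a+c'$, and $d=c\circ c'$ lies in $Z'$.

Suppose that $a$ is smooth on $Z$. For general $b\in Z(K_v)$, both $b$ and $b'=a\circ b$ lie in $Z'$. We claim that $d=c\circ c'$ lies in $Z'$ for general $c\in D_b(K_v)$ and $c'\in D_{b'}(K_v)$. If not, then $c\circ c'$ always lies on one line $m\subset Z$. For general $c$, the curve $D_{b'}$ then lies in the plane spanned by $c$ and $m$, whence $c\in D_{b'}$. Thus $D_b=D_{b'}$, and $c\circ c'$ is a general point of this integral cubic. This is a contradiction.

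Hence $d\in\Omega$. As $d_v\in Z_v'$, the line joining $d_v$ and $y_v$ cuts out $2y_v+d_v$, and \eqref{eq:goal} follows from Lemma \ref{l:sat}.

\subsection{Treatment of case (b)}
We prove \eqref{eq:goal} for all $S$, and all curves $D_v$ as in Lemma \ref{l:sat} which are disjoint from $\PP(W)$. This suffices, by Lemma \ref{l:flag}(ii). We use induction on the length of the tower in Lemma \ref{l:two}. If the tower is trivial then $X$ is rational, and the claim is clear.

Suppose that the claim holds over a quadratic extension $L/K$. The curve $D_v\setminus y_v$ is an open subset of $\PP^1$, so it contains a closed subscheme $b_v$ isomorphic to $\Spec(L\otimes K_v)$. This subscheme spans a $K_v$-line, which cannot pass through the double point $y_v$. The line meets $D_v$ residually in a point $a_v\in(D_v\setminus y_v)(K_v)$. By hypothesis $(b_v)$ is a limit of points of $X(L)$. These span $K$-lines whose residual points tend to $a$. Thus $a\in\Omega$, and Lemma \ref{l:sat} completes the proof of Theorem \ref{t:tan}.

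\section{Weak approximation}\label{s:WA}

\subsection{Isotropic directions}
A line in $X$ through $x\in X^\circ$ will be called a \emph{contact line} if $\nabla F$ is a multiple of $\nabla F(x)$ at each of its points. The use of isotropic directions in the next lemma is familiar from the study of $R$-equivalence; compare Madore \cite{Madore}.

\begin{lemma}\label{l:iso}
Let $X$ be admissible and normal, with $n\geq 5$, and let $x\in X^\circ(K_v)$. Let $w\in T_x$ be a $K_v$-vector independent of $x$, with $x.\nabla F(w)=0$. If the line $\ell$ spanned by $x$ and $w$ is not a contact line, then $x\in X(K_v)^{\tan}$.
\end{lemma}

\begin{proof}
If $F(w)\neq 0$ then $\ell$ cuts out $3x$, and $x$ is tangential. Otherwise $\ell\subset X$, and there exists $y\in\ell(K_v)$ such that $\nabla F(y)$ and $\nabla F(x)$ are independent. Then $x$ is a smooth point of $Z_y$. For general $y'\in X^\circ(K_v)$ near $y$, the implicit function theorem gives smooth $K_v$-points of $Z_{y'}$ near $x$. A general such point is tangential, since $Z_{y'}$ is geometrically integral with a double point at $y'$.
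\end{proof}

Along a contact line $\nabla F$ is a binary quadratic form times a fixed vector, so the line meets $\Sing X$. Theorem \ref{t:five} therefore follows from Theorem \ref{t:tan} and Lemma \ref{l:iso}.

For the rest of this section $X$ is as in Theorem \ref{t:WA}, with points in all completions. We have to show that $\Omega$ contains $X^\circ(K_S)$.

\subsection{Openness}

\begin{lemma}\label{l:open}
The set $\Omega\cap X^\circ(K_S)$ is open and non-empty.
\end{lemma}

\begin{proof}
Let $J$ be the variety of pairs $(y,a)$ such that $y\in X^\circ$, $Z_y$ is geometrically integral, $a$ is a smooth point of $Z_y$, and the line joining $y$ and $a$ is not in $X$. It is geometrically irreducible, its $K_v$-points are Zariski dense, and $(y,a)\mapsto a$ is dominant. To each pair attach the pencil of hyperplanes spanned by $T_y$ and $T_a$, which is a line in the dual space.

If any two of these lines met, they would all be concurrent or coplanar. In the first case a fixed hyperplane would contain every $a$. In the second case $W$ would have codimension at most $3$, contrary to Lemma \ref{l:basic}(i). Thus two general pairs $(y,a),(y',a')\in J(K_v)$ have disjoint pencils. The line $\ell$ joining $a$ and $a'$ is transversal to $X$.

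Projection from $\ell$ identifies the tangent spaces of $X$ at $a$, $a'$ and $a\circ a'$ with $K_v^n/\ell$. In these terms the differential of $\circ$ is $(\alpha,\alpha')\mapsto s\alpha+s'\alpha'$, with $ss'\neq 0$. The tangent spaces of $Z_y$ at $a$ and of $Z_{y'}$ at $a'$ correspond to the members of the two pencils which contain $\ell$, and these are distinct. Hence $\circ:Z_y\times Z_{y'}\dashrightarrow X$ is smooth at $(a,a')$.

The set $\Omega$ is closed under $\circ$, whenever the result is defined and lies in $X^\circ\setminus\PP(W)$ at each place. By Theorem \ref{t:tan}, it therefore contains a non-empty open subset $V$ of $X^\circ(K_S)$.

Now let $x\in\Omega\cap X^\circ(K_S)$. For general $b\in V$ we have $e=x\circ b\in\Omega$, with $e_v\in X^\circ$ and $e_v\neq x_v$ for all $v$. Let $x'$ be close to $x$, with $x'_v\notin T_{e_v}$ for all $v$. Then $b'=x'\circ e$ lies in $V$ and $b'_v\neq e_v$, whence $x'=b'\circ e\in\Omega$. Such points $x'$ are dense in a neighbourhood of $x$.
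\end{proof}

\subsection{Contact lines}
In characteristic $0$ it is classical that a general fibre of the Gauss map is linear. We need a substitute in characteristic $p$. Let $N_x$ be the kernel of the bilinear form $\Theta(x,\cdot,\cdot)$ on $T_x$. Choose a dense affine open subset $U$ of an affine chart of $X^\circ$, on which this form has constant rank and the bundles $T$ and $N$ are trivial. For $x\in U$ put
$$
\Lambda_x=\{w\in N_x:\ F(w)=0,\ u.\nabla F(w)=0\text{ for all }u\in T_x\}.
$$
By \eqref{eq:exp} and \eqref{eq:theta}, this is the union of $\langle x\rangle$ and the contact lines through $x$.

\begin{lemma}\label{l:gauss}
In coordinates $w_i$ on $N_x$, the set $\Lambda_x$ is defined by a possibly empty system of equations $\sum_i a_{ji}(x)w_i^p=0$, with the $a_{ji}$ regular on $U$. In particular it is a linear space, and $\Lambda_{x'}=\Lambda_x$ for all $x'\in\Lambda_x\cap U$.
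\end{lemma}

\begin{proof}
We claim that $\Theta(u,w,w')=0$ for $u\in T_x$ and $w,w'\in N_x$. Put $\tilde x=x+\ve u$, with $\ve^2=0$, and lift $w,w'$ to vectors $w+\ve\dot w$ and $w'+\ve\dot w'$ in $N_{\tilde x}$. Since the first lies in $T_{\tilde x}$, we have $\dot w.\nabla F(x)=-\Theta(x,u,w)=0$. Thus $\dot w\in T_x$, and likewise $\dot w'\in T_x$. It follows that
$$
0=\Theta(\tilde x,w+\ve\dot w,w'+\ve\dot w')=\ve\,\Theta(u,w,w'),
$$
as claimed.

If $p\neq 2$, the forms $u.\nabla F(w)$ therefore vanish on $N_x$. The restriction of $F$ to $N_x$ is then zero if $p\geq 5$, and a linear combination of the $w_i^3$ if $p=3$. If $p=2$, the forms $u.\nabla F(w)$ are linear combinations of the $w_i^2$, and $F(w)=w.\nabla F(w)$ vanishes at their common zeros.

Finally, if $x'\in\Lambda_x\cap U$, then every line in $\Lambda_x$ through $x'$ is a contact line. Hence $\Lambda_x\subset\Lambda_{x'}$, and equality follows by symmetry.
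\end{proof}

Let $\cU$ be the Weil restriction of $U$ along the Frobenius map $K\to K$. It is smooth and geometrically irreducible \cite[\S A.5]{CGP}. It comes with a dominant morphism $\cU\to U$, which identifies $\cU(k)$ with $U(k)$ for $k=K$, and homeomorphically for $k=K_v$. On $\cU$ we can write $a_{ji}=\sum_{r<p}t^ra_{jir}^p$ with regular functions $a_{jir}$. Let $A$ be the matrix of the linear system
$$
\sum_i a_{jir}w_i=0\qquad\text{for all }j,r.
$$
Then $\ker A\subset\Lambda_x$, and for $k=K$ or $K_v$ and $x\in U(k)$ we have $\ker A(x)=\Lambda_x(k)$. Let $\delta$ be the dimension of $\ker A$ at the generic point of $\cU$.

\subsection{Proof of Theorem \ref{t:WA}}
It suffices to show that $x\in\Omega$ whenever each $x_v$ is a general point of $\cU(K_v)$.

If $\delta=1$, no contact line through $x_v$ is defined over $K_v$. The second fundamental form has $n-2\geq 5$ variables, and so is isotropic. Lemma \ref{l:iso} and Theorem \ref{t:tan} give $x\in\Omega$.

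Suppose that $\delta\geq 2$. Over the function field of $\cU$, let $\xi$ be the tautological point of $U$. Choose $w\in\ker A$ independent of $\xi$. Choose $u\in T_\xi$ with $\xi.\nabla F(u)\neq 0$, as we may by Lemma \ref{l:flag}(i). The point
$$
\xi'=\big(w.\nabla F(u)\big)\,\xi-\big(\xi.\nabla F(u)\big)\,w
$$
lies on the contact line spanned by $\xi$ and $w$, and satisfies $\xi'.\nabla F(u)=0$. It defines a rational map $\cU\dashrightarrow X$ over $K$. By Lemma \ref{l:open}, the set $\cU(K)$ is Zariski dense in $\cU$. If $\xi'$ maps into $\Sing X$, then $X$ has a singular $K$-point. In this case $X$ is rational, and we are done.

Otherwise, specialising $\xi$ to $x_v$ gives a vector $u_v$ and a point $x'_v\in X^\circ(K_v)$ on a contact line $\ell_v$ through $x_v$. We have $u_v\in T_{x_v}=T_{x'_v}$ and $x'_v.\nabla F(u_v)=0$. Since $x_v.\nabla F(u_v)\neq 0$, the vector $\nabla F(u_v)$ is not a multiple of $\nabla F(x'_v)$. Thus $x'_v$ and $u_v$ span a line which is not a contact line. By Lemma \ref{l:iso} and Theorem \ref{t:tan}, we have $x'\in\Omega$.

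By Lemma \ref{l:open} there exists $x''\in\Omega$ with $x''_v\in\ell_v\cap U$ for all $v\in S$. Lemma \ref{l:gauss} gives $\Lambda_{x''_v}(K_v)=\Lambda_{x_v}(K_v)$. This space has dimension $\delta$, so $A$ has maximal rank at $x''_v$, and its kernel varies continuously near there. Choose $\mathbf x\in U(K)$ close to $x''$. Then $\PP(\Lambda_{\mathbf x}(K))$ is a linear subspace of $X$ over $K$, which passes close to $x_v$ for each $v\in S$. Weak approximation on this subspace gives a $K$-point close to $x$. This completes the proof of Theorem \ref{t:WA}.

\section{The Hasse principle in six variables}\label{s:HP}

Let $F$ be as in Theorem \ref{t:HP}. By \S\ref{s:not}, we may replace $K$ by a quadratic tower at any time.

\subsection{Reduction to the exceptional families}
Suppose that $X$ is a cone over $\bar K$. Its vertices lie in $W$, which is defined over $K$. If $F$ vanishes on $W$ we are done. Otherwise $p=3$ and $\dim W\geq 2$, so that $F=F_0(x_1,\dots,x_{n-2})+a_1z_1^3+a_2z_2^3$. We may assume that $a_1,a_2$ are independent over the subfield $K^3$ of cubes. Then $K/(a_1K^3+a_2K^3)$ has dimension one over $K^3$. The image of $F_0$ in this quotient is a cubic form in $3(n-2)\geq 12$ variables over the $C_2$-field $K^3$. It has a non-trivial zero, and hence so does $F$.

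If $X$ is geometrically reducible but not a cone, then it contains a unique hyperplane. This has multiplicity one, and so is defined over $K$.

We may therefore assume that $X$ is admissible, and hence normal. By Lemma \ref{l:two} and Theorem \ref{t:tan}(a), it remains to treat $n=6$ when $F$ has the shape \eqref{eq:tri}, or when $p=3$ and $F$ has the shape \eqref{eq:I} or \eqref{eq:II}.

\subsection{Treatment of \eqref{eq:tri}}
The six linear forms are independent. The singular scheme consists of nine lines of multiplicity one, which join three of the coordinate points to the other three. After a quadratic extension each triple is Galois stable. Then $F$ is proportional to $N_1(x)-cN_2(y)$, where $c\in K^*$ and $N_i$ is the norm form of an \'etale cubic algebra $E_i$. We may assume that $E_1,E_2$ are fields, since otherwise there is a zero, and after further quadratic extensions that they are cyclic.

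The result is now a case of the multinorm principle of H\"urlimann \cite{Hur}, which we verify over $K$. For each $v$ we have $c=c_{1,v}c_{2,v}$, where $c_{i,v}\in K_v^*$ is a local norm from $E_i$, and we may take $c_{2,v}=1$ for almost all $v$. The id\`ele $(c_{2,v})$ has trivial Artin symbol in both $E_1$ and $E_2$. It is therefore the product of some $c_2\in K^*$ and an id\`ele norm from $E_1E_2$. By Hasse's norm theorem, $c_2$ is a norm from $E_2$ and $c/c_2$ is a norm from $E_1$. This gives a zero of $F$.

\subsection{Treatment of \eqref{eq:II}}
Let $p=3$. If $\lambda=0$, the scheme $\nabla F=0$ is supported on the $3$-plane $y_1=y_2=0$, with multiplicity one. This $3$-plane is thus defined over $K$. On it $F$ has the shape $\sum_{i\leq 4} a_iz_i^3$, and so has a zero.

If $\lambda\neq 0$, then $\Sing X$ is the plane $y_1=y_2=y_3=0$, and it suffices to show that this plane is defined over $K$. If not, its field of definition is $K(\theta)$, where $\theta^{3^a}=t$ and $a\geq 1$. The substitution $\theta\mapsto\theta+\ve$, with $\ve^3=0$, produces a deformation $y_i=\ve\alpha_i(x)+\ve^2\beta_i(x)$ of the plane on which $\nabla F$ vanishes. Here the $\alpha_i,\beta_i$ are linear forms, and the $\alpha_i$ are not all zero. The equations $\partial F/\partial y_1=\partial F/\partial y_2=0$ give
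$$
(x_1x_3-x_2^2)y_1=\lambda x_3y_3^2,\qquad (x_1x_3-x_2^2)y_2=\lambda x_2y_3^2.
$$
Hence $\alpha_1=\alpha_2=0$, and the irreducible form $x_1x_3-x_2^2$ divides $x_3\alpha_3^2$. Thus $\alpha_3=0$, which is a contradiction.

\subsection{Treatment of \eqref{eq:I}}
Again let $p=3$. If $C$ is a cube then Lemma \ref{l:three} applies. Otherwise we may take $C=y_2^2y_3+cy_3^3$ over $\bar K$. Write $u=u_0+u_1\ve+u_2\ve^2$ and $w=w_0+w_1\ve+w_2\ve^2$, with $\ve^3=0$, and put $\partial=d/d\ve$. After renaming and rescaling the variables,
\begin{equation}\label{eq:jet}
F=\partial^2(uw^2)+cu_0^3.
\end{equation}
The scheme $\nabla F=0$ is given by $w^2=uw=0$. Its components are the plane $w=0$, of multiplicity one, and the plane $\Sigma:w_0=w_1=u_0=0$, which is non-reduced and lies in $X$. The first is therefore defined over $K$. In suitable coordinates over $K$, we obtain
$$
F=\sum_{i=0}^2u_iq_i(w)+N(u)+C_1(w).
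$$
Comparison with \eqref{eq:jet} shows that $N$ is a linear combination of cubes, and that the same is true of $C_1$ modulo $(q_0,q_1,q_2)$. These are linear conditions, so they hold over $K$. Adding linear forms in $w$ to the $u_i$, we may assume that $C_1$ is itself a linear combination of cubes.

The conics $q_i=0$ meet in a non-collinear scheme of length $3$, supported at one geometric point. If this point is rational, then so is the $3$-plane $w_0=w_1=0$ in \eqref{eq:jet}. On it $F$ is a linear combination of four cubes, and so has a zero. Otherwise the scheme is $\Spec E$, where $E=K(\theta)$ and $\theta^3=t$.

Identify $E\otimes\bar K$ with $\bar K[\ve]$, in such a way that $\partial=d/d\theta$. The conics $\partial^2(uw^2)=0$ in $\PP(E)$, for $u\in E$, also meet in a non-collinear copy of $\Spec E$. Any two such copies are projectively equivalent over $K$, and each determines its net of conics. We may thus take $u,w\in E$ and $\sum u_iq_i(w)=\partial^2(uw^2)$. Since $F$ vanishes on $\Sigma$, the form $N+C_1$ is a combination of $u_0^3$, $w_0^3$ and $w_1^3$. These are the $K$-forms $u^3$, $w^3$ and $(\partial w)^3$. Hence
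$$
F=\partial^2(uw^2)+cu^3+aw^3+b(\partial w)^3,\qquad a,b,c\in K.
$$

If $c=0$ there is a zero with $w=0$. Otherwise we adjoin $\sqrt c$ and rescale $u$ and $F$ to make $c=1$. A non-trivial zero then has $w\neq 0$. Put $f=w^3\in K^*$ and $g=(u/w)^3\in K$. The equation $F=0$ becomes
$$
(1-\mathcal C)(g\,dt)+a\,dt+b\,\frac{df}{f}=0,
$$
where $\mathcal C$ is the Cartier operator.

There is an isomorphism $\Omega^1_K/(1-\mathcal C)\Omega^1_K\cong\Br(K)[3]$, which sends $b\,df/f$ to the cyclic algebra $[b,f)$ \cite[\S9.2]{GS}. As $f$ varies, these are exactly the classes split by $L=K[s]/(s^3-s-b)$. Thus $F$ has a non-trivial zero over $K$ if and only if the class of $a\,dt$ is split by $L$. The same criterion holds over each $K_v$. The Albert--Brauer--Hasse--Noether theorem for $L$ now completes the proof of Theorem \ref{t:HP}.

\end{document}
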